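\documentclass[11pt, reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
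\newcommand{\nn}{\mathbf{n}}
\newcommand{\univ}{\mathrm{univ}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\add}{add}
\newcommand{\hBr}{\widehat{\Br}}

\begin{document}

\title{All autoequivalences of the universal mirror for $(\bP^2,\Omega)$ are geometric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Keating and Ward constructed a Weinstein manifold $M_\univ$ mirror to the birational class of $(\bP^2,\Omega)$, and realised a discrete group of birational transformations by symplectomorphisms of it. We determine the full autoequivalence group of its wrapped Fukaya category. It is generated by their group, the shift, and locally finite products of Dehn twists, so all of its elements are induced by symplectomorphisms. We also treat mirrors of finite type. The main input is a classification of complexes supported on an arbitrary configuration of curves in a surface, which settles conjectures of Hacking--Keating and of Uehara.
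\end{abstract}

\section{Introduction}

Let $\Omega=d\log x\wedge d\log y$. Keating and Ward \cite{KW} associate to the birational class of $(\bP^2,\Omega)$ a mirror pair of infinite type. On one side is a smooth surface $U_\univ$, the union of the open log Calabi--Yau surfaces $U_\xi$ with split mixed Hodge structure. On the other is a Weinstein manifold $M_\univ$, the union of their mirrors $M_\xi$. They prove that $\perf U_\univ\simeq\cW(M_\univ)$, and that $\Aut U_\univ$ is the group $\Bir_e(\bP^2,\pm\Omega)$ generated by $\mathrm{GL}_2(\Z)$ and $(x,y)\mapsto(x,y/(1+x))$. Their main theorem realises each element $\phi$ of this group by a symplectomorphism $\phi^\vee$ of $M_\univ$.

This gives one subgroup of the autoequivalences of $\cW(M_\univ)$. We ask: what are the others, and do they also come from symplectomorphisms?

\begin{theorem}[Theorems \ref{thm:univ-B} and \ref{thm:univ-A}]\label{thm:main}
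We have
\[
\Auteq\cW(M_\univ)\;\cong\;\Z\times\big(\hBr\rtimes\Bir_e(\bP^2,\pm\Omega)\big).
\]
Here $\Z$ acts by shifts, $\Bir_e(\bP^2,\pm\Omega)$ acts through the maps $\phi^\vee$, and $\hBr$ is generated by Dehn twists in Lagrangian spheres and locally finite products of them. In particular, every autoequivalence of $\cW(M_\univ)$ is induced by a graded exact symplectomorphism of $M_\univ$.
\end{theorem}

A locally finite product is an infinite composition of maps with disjoint compact supports, each a finite word in Dehn twists. These cannot be avoided, as $\Pic U_\univ$ is uncountable. They are exact, but need not have the compactly supported primitives required in \cite{KW}. After Viterbo restriction to any one $M_\xi$, finite words suffice.

The difficulty is that $U_\univ$ contains infinitely many $(-2)$-curves, in configurations of finite, affine and indefinite type. The following result handles all of them at once.

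\begin{theorem}[Theorem \ref{thm:brick}]\label{thm:intro-brick}
Let $X$ be a smooth quasi-projective surface. Suppose that $E\in D(X)$ has proper support of dimension at most one, and that
\[
E\otimes\omega_X\cong E,\qquad \Hom^{<0}(E,E)=0,\qquad \Hom(E,E)=\C.
\]
Then a product of spherical twists in line bundles on $(-2)$-curves takes $E$ to a shift of a sheaf. This sheaf can be taken to be a line bundle on a $(-2)$-curve, or else to have nef support cycle.
\end{theorem}

For the proof, we take the Zariski decomposition of the support cycle of the top cohomology sheaf of $E$, and use twists to minimise its positive part. Minimality forces the top cohomology to have many subobjects supported on the negative part. An Euler characteristic estimate then shows that it splits off.

\subsection{Mirrors to autoequivalences of open log Calabi--Yau surfaces}
Write $\Br(U)$ for the group generated by the twists in line bundles on $(-2)$-curves in $U$. We call $D$ \emph{semi-definite} if its intersection form is negative semi-definite but not definite. The next theorem extends \cite[Corollary 1.3]{KW} from $\Aut U$ to all autoequivalences.

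\begin{theorem}[Propositions \ref{prop:finite} and \ref{prop:all-bir}, Theorem \ref{thm:finite-A}]\label{thm:intro-finite}
Let $(Y,D)$ be a log Calabi--Yau surface with maximal boundary and distinguished complex structure, let $U=Y\setminus D$, and let $M$ be its mirror.
\begin{enumerate}
\item If $D$ is not semi-definite, then $\Auteq\cW(M)\cong\Z\times(\langle\Br(U),\Pic U\rangle\rtimes\Aut U)$.
\item If $H_1(U;\Z)=0$, then, for any $D$, every autoequivalence of $\cW(M)$ is induced by a graded symplectomorphism of $M$.
\end{enumerate}
\end{theorem}

Some hypothesis is needed in (2): as observed in \cite{KW}, the translations of $U=(\C^*)^2$ act on the mirror by changing local systems.

Theorem \ref{thm:intro-brick} also proves the conjectures of Hacking and Keating on spherical objects and on compactly supported autoequivalences \cite[Conjectures 1.4 and 1.5]{HK2}, and Uehara's conjecture on autoequivalences of projective surfaces \cite[Conjecture 1.2]{Ue2}. See Corollaries \ref{cor:brick} and \ref{cor:conj}. The description of the categorical symplectic mapping class group in \cite[Theorem 1.6]{HK2} therefore holds unconditionally.

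\subsection{Earlier work}
Keating, Smith and Wemyss \cite[Section 7]{KSW} split the embedding of \cite{KW}, assuming a non-exact extension of homological mirror symmetry. Theorem \ref{thm:main} gives a retraction onto $\Bir_e(\bP^2,\pm\Omega)$ without that assumption, defined on any group of graded symplectomorphisms that acts on $\cW(M_\univ)$.

Spherical objects and autoequivalences were classified for chains of $(-2)$-curves by Ishii and Uehara \cite{IU}, and for cycles by Uehara \cite{Ue1}. For the null category of an ADE resolution, spherical objects were classified by Bapat, Deopurkar and Licata \cite{BDL}, and complexes without negative self-extensions by Hara and Wemyss \cite{HW}. Shimpi \cite{Sh} treats all such complexes on a single contracted curve.

From \cite{HW} we take the strategy of reducing cohomological amplitude in a perverse heart. From \cite{IU,Ue2} we take the strategy of correcting the images of points by twists. The positive part of a Zariski decomposition is harmonic along a finite type subdiagram, and the idea of minimising such a quantity owes something to the harmonic heights of \cite{Op}; no result of that paper is used.

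\subsection{What is not proved}
One would ultimately like to know the symplectic mapping class groups themselves. We determine their images in the autoequivalence groups, but not the kernels. We also do not give a presentation of $\hBr$.

\subsection*{Conventions}
We work over $\C$, and $D(X)$ is the bounded derived category of coherent sheaves. Autoequivalences are $\C$-linear $A_\infty$ quasi-equivalences up to homotopy. For projective $X$, these are the usual exact autoequivalences of $D(X)$.

\section{Complexes supported on curves}\label{sec:curves}

\subsection{Statement, and the case of sheaves}
Let $X$ be a smooth quasi-projective surface. All complexes in this section have proper support of dimension at most one. For such a complex $F$, let $[F]$ be the alternating sum of the one-dimensional support cycles of its cohomology sheaves $\cH^i(F)$. Riemann--Roch gives $\chi(F,G)=-[F]\cdot[G]$.

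Call $F$ \emph{Calabi--Yau} if $F\otimes\omega_X\cong F$. If $F$ or $G$ is Calabi--Yau, then $\Hom^i(F,G)\cong\Hom^{2-i}(G,F)^*$, and we write $F\perp G$ when all these groups vanish. Call $F$ a \emph{brick} if $\Hom^{<0}(F,F)=0$ and $\Hom(F,F)=\C$.

A spherical object $S$ defines an autoequivalence $T_S$ \cite{ST}, with
\begin{equation}\label{eq:twist}
\Hom^*(S,F)\otimes S\to F\to T_SF,\qquad [T_SF]=[F]+([F]\cdot[S])[S],\qquad T_SS=S[-1].
\end{equation}
For a subset $Z\subset X$, let $\Br(Z)$ be the group generated by the $T_{\cO_C(n)}$, where $n\in\Z$ and $C\subset Z$ is a $(-2)$-curve. It is normalised by $\Pic X$ and commutes with $\otimes\,\omega_X$. By \cite[Lemma 4.15]{IU},
\begin{equation}\label{eq:linebundle}
T_{\cO_C(-1)}\circ T_{\cO_C}\simeq\cO_X(C)\otimes(-).
\end{equation}

\begin{theorem}\label{thm:brick}
Let $E$ be a Calabi--Yau brick with support $Z$. There is $\beta\in\Br(Z)$ such that $\beta E$ is a shift of a sheaf $F$, where either $F\cong\cO_C(n)$ for a $(-2)$-curve $C\subset Z$, or $[F]$ is nef.
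\end{theorem}

\begin{corollary}\label{cor:brick}
Let $E$ be as in Theorem \ref{thm:brick}.
\begin{enumerate}
\item If $E$ is spherical, it lies in the $\Br(Z)$-orbit of some $\cO_C(n)$.
\item If $[E]\cdot C=0$ for all curves $C\subset Z$, then $[E]$ or $-[E]$ is effective. If $[E]=0$, then the $\Br(Z)$-orbit of $E$ contains a shifted skyscraper sheaf.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) we have $[F]^2=-2$, so $[F]$ is not nef. The shift is absorbed using $T_SS=S[-1]$. In (2), the group $\Br(Z)$ fixes $[E]$, and a zero-dimensional sheaf which is a brick is a skyscraper.
\end{proof}

Fix $E$ and $Z$ for the rest of the section. Let $\cD\subset D(X)$ consist of the complexes supported in $Z$, and let $\cA\subset\cD$ be the heart of sheaves.

Every curve $C\subset Z$ has $K_X\cdot C=0$. Indeed, pulling back a suitable $\cH^i(E)$ to the normalisation of $C$ and dividing by torsion gives a nonzero vector bundle invariant under $\otimes\,\omega_X$. By adjunction, $C$ is a $(-2)$-curve whenever $C^2<0$.

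\begin{lemma}\label{lem:sheaf}
If $F\in\cA$ is a brick, then some element of $\Br(\Supp F)$ takes $F$ to a sheaf which is either some $\cO_C(n)$ or has nef cycle.
\end{lemma}

\begin{proof}
Suppose that $[F]\cdot C<0$. Then $C$ is a $(-2)$-curve in $\Supp F$. The sheaf $F$ is pure, since a subsheaf $\cO_p$ would give a non-scalar endomorphism $F\to\cO_p\to F$. So $\cH om(\cO_C,F)\subset F$ is a nonzero vector bundle on $C$.

Let $S=\cO_C(n)$ be a summand of maximal degree. Then $\Hom(S,F)\otimes S\to F$ is injective. If $F\not\cong S$, then $\Hom(F,S)=0$ because $F$ is a brick, so $\Ext^2(S,F)=0$. By \eqref{eq:twist}, $T_SF$ is a sheaf with strictly smaller cycle. We conclude by induction.
\end{proof}

\subsection{A minimal counterexample}
It remains to move $E$ to a shift of a sheaf. Suppose that this is impossible. Consider the orbit of $E$ under the group generated by $\Br(Z)$, $\Pic X$ and the shift. Its members are Calabi--Yau bricks, and none is a sheaf.

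Let $a<0$ be the largest integer such that some member has its cohomology sheaves in degrees $[a,0]$. Let $\cS$ be the set of all such members. By the choice of $a$, each has $\cH^0\neq0$.

An effective divisor has a Zariski decomposition $P+N$. Here $P$ and $N$ are effective $\Q$-divisors, $P$ is nef, the components of $N$ span a negative definite lattice, and $P$ has degree zero on each of them. For divisors supported on $Z$, the denominators of $P$ are bounded.

We may therefore replace $E$ by a member of $\cS$ for which, writing $[\cH^0(E)]=P+N$, the sum of the coefficients of $P$ is minimal and, subject to this, $N$ has the fewest components. Let $J$ be the set of these components. It is a possibly empty union of ADE configurations. The group $\Br(J)$ fixes $P$, and acts on $\R J$ through the finite Weyl group.

\begin{lemma}\label{lem:strict}
If $E'\in\cS$ and $[\cH^0(E')]=P+x$ with $x\in\Q J$, then every curve of $J$ has strictly positive coefficient in $x$.
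\end{lemma}

\begin{proof}
Let $P'$ be the positive part of $P+x$. Write $P'-P=u-u'$, with $u,u'$ effective and without common components. As $P'\le P+x$, the divisor $u$ is supported on $J$. Hence $0\le(P'-P)\cdot u\le u^2$, and so $u=0$.

Thus $P'\le P$, and $P'=P$ by minimality. The negative part is then $x$, so $x$ is effective. Its support is all of $J$ by the minimality of $J$.
\end{proof}

\subsection{A perverse heart}
If $(\cT',\cF')$ is a torsion pair in a heart, the \emph{tilt at $\cT'$} is the heart generated under extensions by $\cF'$ and $\cT'[-1]$. Any heart lying in degrees $[0,1]$ with respect to a given one is such a tilt; see \cite{HRS} for background.

Call an object of $\cD$ \emph{light} if it is supported on the curves of $J$. Let $\cT\subset\cA$ consist of the sheaves with no light quotient of negative Euler characteristic. Let $\cF\subset\cA$ consist of the light sheaves all of whose nonzero subsheaves have negative Euler characteristic.

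These form a torsion pair. Clearly $\Hom(\cT,\cF)=0$. Given a sheaf, choose a light quotient with minimal $\chi$ and, subject to this, maximal kernel. The quotient lies in $\cF$ and the kernel in $\cT$.

Let $\cB=\langle\cF[1],\cT\rangle$, so that $\cA$ is the tilt of $\cB$ at $\cF[1]$. This is a heart of perverse coherent sheaves as in \cite{VdB}; we prove what we need about it. From now on, $H^k$, the truncations $\tau$, and $\cD^{\le k}$, $\cD^{\ge k}$ refer to $\cB$. Tensoring with $\omega_X$ preserves $\cB$. So the $H^k$ of a Calabi--Yau object are Calabi--Yau, and $\Hom^{>2}$ vanishes between objects of $\cB$.

\begin{lemma}\label{lem:heart}
\begin{enumerate}
\item There is an additive integer-valued function $\theta$ on light objects which is positive on the nonzero light objects of $\cB$. These objects form a Serre subcategory of finite length.
\item For $C\in J$, the sheaf $\cO_C(-1)$ is simple in $\cB$. Every light simple object $S$ is a shift of a spherical sheaf, and $T_S\in\Br(J)$.
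\item For such $S$, the twist $T_S$ preserves $\cD^{\ge0}$. If $G\in\cD^{\le0}$ and $\Hom(G,S)=0$, then $T_SG\in\cD^{\le0}$. The heart $T_S\cB$ is the tilt of $\cB$ at $\add S$, and $T_S^{-1}\cB$ is generated under extensions by $S[1]$ and some objects of $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
No nonzero effective divisor on $J$ is nef. So, by Lemma \ref{lem:sheaf}, a light one-dimensional sheaf which is a brick lies in the $\Br(J)$-orbit of some $\cO_C(n)$. It is therefore spherical, its twist lies in $\Br(J)$, and its cycle is a root.

(1) Let $\deg$ denote the sum of the coefficients of the cycle. Choose $m$ larger than the degree of every root, and put $\theta=m\chi+\deg$. This is positive on nonzero light sheaves in $\cT$, and negative on bricks in $\cF$. Every sheaf in $\cF$ is an iterated extension of bricks in $\cF$, as one sees by passing repeatedly to the kernel and image of a non-invertible endomorphism. So $\theta$ is positive on the nonzero objects of $\cF[1]$. The light objects form a Serre subcategory because restriction to the complement of $J$ is exact on $\cB$.

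(2) The first claim holds because $\theta(\cO_C(-1))=1$. A light simple object is a brick lying in $\cT$ or in $\cF[1]$. It is not a skyscraper, since for $p\in C\in J$ the sequence $0\to\cO_C(-1)\to\cO_p\to\cO_C(-2)[1]\to0$ is exact in $\cB$. So the first paragraph applies.

(3) As $S$ is simple, $\Hom(S,G)\otimes S\to G$ is injective for $G\in\cB$. By \eqref{eq:twist}, $T_S$ preserves $\cD^{\ge0}$. For $G\in\cD^{\le0}$, duality gives $T_SG\in\cD^{\le1}$ and $H^1(T_SG)=\Hom(G,S)^*\otimes S$. Thus $T_S\cB$ is the tilt at $\add S$. The last claim follows by applying $T_S^{-1}$ to the torsion pair $(\add S,\ \cB\cap T_S\cB)$ of $\cB$.
\end{proof}

\begin{lemma}\label{lem:chamber}
Let $\gamma\colon\R J\to\R$ be linear. There is $\beta\in\Br(J)$ such that $\gamma\circ\beta^{-1}$ is non-negative on each curve of $J$, and $\beta^{-1}\cA$ is the tilt of $\cB$ at a torsion class of light objects.
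\end{lemma}

\begin{proof}
After a small perturbation, we may assume that $\gamma$ vanishes on no root. Call a tilt \emph{negative} if its torsion class consists of light objects, with $\gamma<0$ on the cycles of the nonzero ones.

We claim that two successive negative tilts, at $\cT_1$ and then at $\cT_2$, compose to a negative tilt. An object of $\cT_2$ has a canonical quotient in $\cT_1[-1]$. This quotient lies in $\cT_2$ and has $\gamma\ge0$, so it vanishes. Hence $\cT_2$ lies in the original heart. The composite is then the tilt at the class of extensions of objects of $\cT_2$ by objects of $\cT_1$, which proves the claim.

Start with $\beta=1$. If $\gamma\beta^{-1}(C)<0$ for some $C\in J$, replace $\beta$ by $T_{\cO_C(-1)}^{-1}\beta$. By Lemma \ref{lem:heart}, this changes $\beta^{-1}\cB$ by a negative tilt. It also reduces the number of positive roots on which $\gamma\beta^{-1}$ is negative. Eventually $\gamma\beta^{-1}$ is positive on all curves of $J$. Then $\beta^{-1}\cA$, which is the tilt of $\beta^{-1}\cB$ at $\beta^{-1}\cF[1]$, is one further negative tilt.
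\end{proof}

For each $C\in J$, choose a surjection $\cH^0(E)\to\cO_C(n_C)$. Tensor $E$ with a high power of an ample line bundle. We may then assume that $n_C\ge0$, and that the kernels of these surjections and all the $\cH^k(E)$ have vanishing first sheaf cohomology. They therefore lie in $\cT$. In particular $H^k(E)=\cH^k(E)$ for all $k$.

\begin{definition}
An object $E'\in\Br(J)\cdot E$ is \emph{admissible} if it lies in $\cD^{\ge a}\cap\cD^{\le0}$. For such an object we write $B=H^0(E')$. As $\Br(J)$ changes nothing away from $J$, we have $[B]=P+x$ with $x\in\Q J$.
\end{definition}

We will use the following two properties of an admissible object.
\begin{itemize}
\item[(S)] For each nonzero linear $\gamma\colon\R J\to\R$, some light subobject $Y\subset B$ has $\gamma([Y])<\gamma(x)$.
\item[(Q)] For each nonzero linear $\gamma\colon\R J\to\R$, some light quotient $Q$ of $B$ has $\gamma([Q])>0$.
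\end{itemize}

\begin{lemma}\label{lem:SQ}
The object $E$ satisfies \textup{(Q)}. If $E'$ is admissible and $H^a(E')$ has no nonzero light subobject, then $B\ne0$ and $E'$ satisfies \textup{(S)} and \textup{(Q)}.
\end{lemma}

\begin{proof}
By construction, $\cO_C(n_C)$ is a quotient of $H^0(E)$ in $\cB$. A non-split extension of $\cO_C(n_C)$ by $\cO_C(-2)$ on $C$ has vanishing first cohomology, so it lies in $\cT$. Hence $\cO_C(-2)[1]$ is a further quotient. These two quotients have cycles $C$ and $-C$, which gives (Q) for $E$.

Now take $E'$ as in the statement. Given $\gamma$, take $\beta$ from Lemma \ref{lem:chamber}, with torsion pair $(\cT',\cF')$ in $\cB$. By hypothesis $H^a(E')\in\cF'$. So $\beta E'\in\cS$, and $\cH^0(\beta E')=\beta(B/Y)$, where $Y\in\cT'$ is the torsion part of $B$. In particular $B\neq0$. By Lemma \ref{lem:strict}, all coefficients of $\beta(x-[Y])$ are positive. If $\gamma\ne0$, applying $\gamma\beta^{-1}$ gives (S).

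For (Q), choose $C\in J$ with $\gamma\beta^{-1}(C)>0$. The sheaf $\beta(B/Y)$ has $C$ in its support, so there is a nonzero map from $B/Y$ to some $R=\beta^{-1}\cO_C(n)$. This map factors through $H^0(R)\in\cF'$. Its image $Q\subset H^0(R)$ is a light quotient of $B$, and lies in $\cF'\subset\beta^{-1}\cA$. Thus $\beta Q$ is a light sheaf with a nonzero map to $\cO_C(n)$. Its cycle is effective and contains $C$, so $\gamma([Q])>0$.
\end{proof}

\subsection{Removing light subobjects}
For admissible $E'$, let $\Sigma_k$ be the set of light simple objects $S$ with $S\perp H^l(E')$ for all $l<k$. In particular $\Sigma_a$ contains every light simple object. Say that $E'$ is \emph{clean in degree $k$} if $H^k(E')$ has no subobject belonging to $\Sigma_k$.

\begin{proposition}\label{prop:clean}
There is an admissible object which is clean in all degrees $a\le k\le0$.
\end{proposition}

\begin{proof}
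We argue by induction on $k$, starting from $E$ with $k=a$. Let $E'$ be admissible and clean in all degrees below $k$. It satisfies (Q) by Lemma \ref{lem:SQ}.

\emph{One step.} Suppose that $S\in\Sigma_k$ is a subobject of $H^k(E')$. Since $S\perp\tau_{<k}E'$, the inclusion lifts to a map $S\to E'[k]$. A nonzero map $B\to S$ would give a composite $E'\to B\to S\to E'[k]$ which is nonzero on $H^0$. As $E'$ is a brick, this would force $k=0$ and $E'\cong S$. That is impossible, because $S$ is a shift of a sheaf. So $\Hom(B,S)=0$.

By Lemma \ref{lem:heart}(3), $T_SE'$ is admissible, and
\[
\tau_{<k}T_SE'\cong\tau_{<k}E',\qquad\tau_{\ge k}T_SE'\cong T_S\tau_{\ge k}E'.
\]
So $T_SE'$ is still clean below degree $k$, and $\Sigma_k$ is unchanged. We repeat this step for as long as possible.

\emph{Termination.} Suppose that the process uses an infinite sequence $S_1,S_2,\dots$. Put
\[
\beta_n=T_{S_n}\cdots T_{S_1},\qquad\cB_n=\beta_n^{-1}\cB,\qquad R_n=\beta_{n-1}^{-1}S_n.
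\]
Then $R_n$ is simple in $\cB_{n-1}$, and $\cB_n$ is generated by $R_n[1]$ and objects of $\cB_{n-1}$.

We claim that $\cB_n=\langle\cF_n[1],\cT_n\rangle$ for a torsion pair $(\cT_n,\cF_n)$ in $\cB$. Assume this for $n-1$. Being simple, $R_n$ lies in $\cT_{n-1}$ or in $\cF_{n-1}[1]$. It has a nonzero map to $(\tau_{\ge k}E')[k]\in\cD^{\ge0}$, which rules out the second case. So $R_n\in\cB$, and $\cB_n$ lies in degrees $[-1,0]$. This proves the claim. The classes $\cF_n$ increase with $n$, and $R_n\in\cF_n$.

The function $\theta_n=\theta\circ\beta_n$ is positive on the nonzero light objects of $\cB_n$. Thus $\theta_{n-1}(R_n)>0>\theta_m(R_n)$ for all $m\ge n$, so the $\theta_n$ are pairwise distinct. By \eqref{eq:twist}, $\theta_n(G)=\theta(G)+\lambda_n([G])$ for some $\lambda_n\in\Hom(\Z J,\Z)$. Hence $|\lambda_n|\to\infty$, and a subsequence of $\lambda_n/|\lambda_n|$ converges to some $\lambda\neq0$.

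Since $\beta_nE'\in\cD^{\le0}$, we have $B\in\cT_n$ for all $n$. Every light quotient $Q$ of $B$ therefore has $\theta_n(Q)\ge0$ for all $n$, and so $\lambda([Q])\ge0$. This contradicts (Q) for $\gamma=-\lambda$.
\end{proof}

\subsection{The top cohomology splits off}
Fix $E'$ as in Proposition \ref{prop:clean}. By Lemma \ref{lem:SQ}, it satisfies (S), and $B\neq0$.

\begin{lemma}\label{lem:ext}
For $l<0$ and $F=H^l(E')$, we have $\Ext^1(B,F)=0$.
\end{lemma}

\begin{proof}
A map $f\colon B\to F[1]$ lifts to $(\tau_{\le l}E')[l+1]$, because $\Hom(B,\cD^{\le-3})=0$. Consider the composite
\[
E'\to B\to(\tau_{\le l}E')[l+1]\to E'[l+1].
\]
It has negative degree, or else is an endomorphism which vanishes on $H^0$. In both cases it is zero, as $E'$ is a brick.

So the map $E'\to(\tau_{\le l}E')[l+1]$ factors through $(\tau_{>l}E')[l]\in\cD^{\ge1}$, and therefore vanishes. It follows that $f$ factors through $(\tau_{<0}E')[1]\in\cD^{\le-2}$. Hence $f=0$.
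\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brick}]
We show by induction on $l$ that all composition factors of light subobjects of $B$ lie in $\Sigma_l$. This is trivial for $l=a$. Assume it for some $l<0$, and let $F=H^l(E')$.

As $E'$ is clean in degree $l$, we have $\Hom(Y,F)=0$ for every light $Y\subset B$. By duality, $\Ext^2(F,Y)=0$. Also $[F]\cdot P\ge0$, because $[F]$ is effective away from $J$, and $P$ is nef and orthogonal to $J$.

Suppose that $[F]\cdot(-)$ is nonzero on $\R J$. Take $Y$ as in (S) for this function. Using Lemma \ref{lem:ext} and duality, we get
\[
-[F]\cdot x<\chi(F,Y)\le\dim\Hom(F,Y)\le\dim\Hom(F,B)\le\chi(F,B)\le-[F]\cdot x,
\]
which is absurd. So $[F]$ is orthogonal to $J$. Then $\chi(F,B)=-[F]\cdot P\le0$, and Lemma \ref{lem:ext} gives $F\perp B$.

For each light $Y\subset B$, we now have $\Hom(F,Y)=\Ext^2(F,Y)=0$ and $\chi(F,Y)=0$. So $F\perp Y$. A composition factor of $Y$ is a quotient of two such subobjects, so it too is orthogonal to $F$, and lies in $\Sigma_{l+1}$. This completes the induction.

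Along the way we showed that $B\perp H^l(E')$ for all $l<0$. So $B$ is a summand of $E'$, and $E'=B$. Now $\Sigma_0$ contains all light simple objects, and $B$ has no nonzero light subobject. In particular $\cH^{-1}(B)=0$. Thus $E'$ is a sheaf, which is the desired contradiction.
\end{proof}

\section{Autoequivalences}\label{sec:auteq}

\subsection{The universal surface}
We recall the following from \cite[Section 2]{KW}. The surface $U_\univ$ contains $(\C^*)^2$. The complement is a disjoint union of infinite chains of $(-2)$-curves $C_\nn,C_{2\nn},\dots$, one chain for each primitive $\nn\in\Z^2$. Each index $\xi$ determines a log Calabi--Yau pair $(Y_\xi,D_\xi)$ and a finite set $S_\xi\subset\Z^2\setminus\{0\}$, with
\[
U_\xi=Y_\xi\setminus D_\xi=U_\univ\setminus\bigcup_{v\notin S_\xi}C_v.
\]
The inclusion $U_\xi\subset Y_\xi$ extends to a morphism $U_\univ\to Y_\xi$. The dg category $\perf U_\univ$ is the limit of the $\perf U_\xi$ under the restriction functors, which we denote by $r_\xi$.

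\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The functor $r_\xi$ exhibits $\perf U_\xi$ as the dg quotient of $\perf U_\univ$ by the complexes supported on $W=U_\univ\setminus U_\xi$.
\item Let $\Phi$ be an autoequivalence and $\Psi$ an endofunctor of $\perf U_\univ$. If $r_\xi\Phi\simeq r_\xi\Psi$ for all $\xi$, then $\Phi\simeq\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Essential surjectivity follows by extending to $Y_\xi$ and pulling back. For full faithfulness it suffices to show that, for perfect $G$,
\[
\varinjlim_\Delta H^*(U_\univ,G(\Delta))\cong H^*(U_\xi,G),
\]
where $\Delta$ runs over the possibly infinite effective divisors supported on $W$.

First replace $W$ by a locally finite disjoint union of quasi-compact curves $C_i$. Local cohomology along this union is the product of the local cohomologies along the $C_i$. Up to a shift, each factor is $\varinjlim_nH^*(G\otimes\cO_{nC_i}(nC_i))$. The colimit over all sequences $(n_i)$ commutes with the product, which proves the formula in this case. In general, apply this twice: first to the curves $C_{j\nn}\subset W$ with $j$ even, and then to what remains of those with $j$ odd.

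(2) Pass to a cofinal sequence of indices $\xi$. The ambiguity is $\varprojlim^1$ of the automorphism groups of the functors $r_\xi\Phi$. By (1), these groups are $\cO(U_\xi)^*$. This equals $\C^*$ once $S_\xi$ spans $\R^2$, so $\varprojlim^1$ vanishes.
\end{proof}

\subsection{Correcting the images of points}
Let $X$ be either a smooth connected quasi-projective surface or $U_\univ$. A \emph{finite open} $V\subset X$ means $X$ itself in the first case, and some $U_\xi$ in the second. Write $r_V$ for restriction to $V$.

For $\Phi\in\Auteq\perf X$ and a closed point $p$, set $E_p=\Phi^{-1}\cO_p$. Let $\Reg\Phi$ be the set of $p$ for which $E_p$ is a shifted skyscraper sheaf.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item $\Phi$ preserves properness of supports, and each $E_p$ is a Calabi--Yau brick.
\item For each finite open $V$, there are a finite open $V'\supset V$ and a perfect complex $\cK$ on $V'\times V$, with support proper over $V$, such that $r_V\Phi$ is $r_{V'}$ followed by the integral transform with kernel $\cK$. The fibre of $\cK$ over $p\in V$ is $E_p^\vee\otimes\omega_X[2]$.
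\item $\Reg\Phi$ is open. On it, $E_p\cong\cO_{f(p)}[n]$ for an integer $n$ and an injective morphism $f$. If $E_p\cong\cO_p$ for all $p\in V$, then $r_V\Phi\simeq L\otimes r_V$ for some $L\in\Pic V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An object $G$ has proper support if and only if $\Hom^*(F,G)$ is finite-dimensional for all $F$. Indeed, a non-proper support contains either a closed affine curve $\Gamma$ or an infinite closed discrete set $\Gamma$, and we can take $F=\cO_\Gamma^\vee$. For $G$ with proper support, $G\otimes\omega_X[2]$ represents $\Hom(G,-)^*$. So $\Phi$ also preserves the Calabi--Yau property.

(2) Suppose first that $X=U_\univ$, and let $G_v=\cO_{C_v}\oplus\cO_{C_v}(1)$. As $G_v$ generates $D(C_v)$,
\begin{equation}\label{eq:meets}
\Supp E_p\cap C_v\neq\emptyset\iff p\in\Supp\Phi G_v.
\end{equation}
Only finitely many $\Phi G_v$ are nonzero on $V$. For if $v_1,v_2,\dots$ were distinct such indices, the perfect complex $\Phi(\bigoplus_iG_{v_i}^{\oplus i})$ would have fibres of unbounded dimension on $V$. So some finite open $V'\supset V$ contains $\Supp E_p$ for all $p\in V$. Then $r_V\Phi$ kills the complexes supported off $V'$, and factors through $r_{V'}$ by Lemma \ref{lem:local}. In the quasi-projective case take $V'=X$.

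Choose a smooth projective compactification $\overline{V'}$. The induced functor $\perf\overline{V'}\to\perf V$ has a kernel \cite[Theorem 8.9]{To}, which is perfect because $\overline{V'}$ is smooth \cite[Lemma 2.8]{TV}. Serre duality and the identity $\Hom^*(\Phi F,\cO_p)=\Hom^*(F,E_p)$ identify its fibres. These are supported in $V'$, which gives the claim.

(3) Near a point of $\Reg\Phi$, the support of $\cK$ is finite over $V$. The pushforward of $\cK$ to $V$ has a one-dimensional fibre at this point, so it is locally a shifted line bundle. Hence $\cK$ is locally a shifted line bundle on the graph of a morphism $f$. This morphism is injective, since $E_p\perp E_{p'}$ for $p\ne p'$. The last claim is the case where the graph is the diagonal.
\end{proof}

Call $\Phi$ \emph{birational} if $\Reg\Phi\neq\emptyset$. For projective $X$ this is the notion of $K$-equivalent type in \cite{Ue2}.

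\begin{lemma}\label{lem:correct}
\begin{enumerate}
\item If some $E_p$ has support of dimension at most one and $[E_p]=0$, then $\Phi$ is birational.
\item Let $\Phi$ be birational and $p\notin\Reg\Phi$. Then $\Supp E_p$ is a connected curve disjoint from $f(\Reg\Phi)$. There is $\beta\in\Br(\Supp E_p)$ such that $\Reg(\Phi\beta^{-1})$ contains $p$ and $\Reg\Phi$, and the associated morphism extends $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Corollary \ref{cor:brick}(2), $\Phi\beta^{-1}$ is birational for some $\beta\in\Br(X)$. Since $\beta$ fixes general skyscrapers, $\Phi$ is birational too.

(2) We have $E_p\perp E_{p'}$ for $p'\in\Reg\Phi$. So the support of $E_p$ avoids $f(\Reg\Phi)$, and has dimension at most one. It is connected because $E_p$ is a brick.

For a line bundle $L$, the number $\chi(L,E_p)=\rk\Phi L$ does not depend on $p$. Evaluating on $\Reg\Phi$ shows that it does not depend on $L$ either. Hence $L\cdot[E_p]=0$ for all $L$. By Corollary \ref{cor:brick}(2), $\pm[E_p]$ is effective. Taking $L$ ample on a finite open containing $\Supp E_p$ gives $[E_p]=0$.

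The same corollary now provides $\beta$, and shows that the support is not a point. The element $\beta$ fixes $\cO_q$ for all $q\in f(\Reg\Phi)$.
\end{proof}

If $\Phi$ is birational, then so is $\Phi^{-1}$, and the two associated rational maps are inverse to each other. By Lemma \ref{lem:correct}(2), both are regular at every point. So the birational autoequivalences form a group $\Auteq^{\mathrm{bir}}\perf X$, and the action on general points defines a split surjection
\[
\rho\colon\Auteq^{\mathrm{bir}}\perf X\to\Z\times\Aut X.
\]

\begin{proposition}\label{prop:finite}
Let $\Phi\in\ker\rho$, and let $V$ be a finite open. There are $\beta\in\Br(X)$ and $L\in\Pic V$ with $r_V\Phi\simeq L\otimes r_V\beta$. In particular, for quasi-projective $X$,
\[
\Auteq^{\mathrm{bir}}\perf X=\Z\times\big(\langle\Br(X),\Pic X\rangle\rtimes\Aut X\big).
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:correct}(2) repeatedly to points of $V$. The closed set $V\setminus\Reg$ strictly decreases at each step, so it is eventually empty. Now apply Lemma \ref{lem:kernel}(3).
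\end{proof}

\begin{corollary}\label{cor:conj}
\begin{enumerate}
\item Let $X$ be a smooth projective surface with $K_X\not\equiv0$ and no relatively minimal elliptic fibration. Then $\Auteq D(X)=\Z\times(\langle\Br(X),\Pic X\rangle\rtimes\Aut X)$.
\item Let $(Y,D)$ be a log Calabi--Yau surface, with inclusion $\iota\colon D\to Y$. Every spherical object of $D(Y)$ lies in the $\Br(Y)$-orbit of some $\cO_C(n)$. The autoequivalences $\Phi$ of $D(Y)$ with $\iota^*\Phi\simeq\iota^*$ form the group
\[
\langle\Br(Y\setminus D),\Pic(Y,D)\rangle\rtimes\Aut(Y,D;\mathrm{pt}).
\]
Here $\Pic(Y,D)$ consists of the line bundles trivial on $D$, and $\Aut(Y,D;\mathrm{pt})$ of the automorphisms fixing $D$ pointwise.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) All autoequivalences are birational, by \cite[Theorem 1.1]{Ue2}.

(2) A spherical object is Calabi--Yau. As $K_Y\not\equiv0$, its support has dimension at most one, and Corollary \ref{cor:brick}(1) applies.

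If $\iota^*\Phi\simeq\iota^*$, then adjunction gives $E_p\cong\cO_p$ for all $p\in D$. So the corrections of Lemma \ref{lem:correct}(2) use only curves disjoint from $D$. After making them, we are left with an automorphism fixing $D$ pointwise and a line bundle. The latter is trivial on $D$, since $\iota^*\Phi\cO_Y\cong\cO_D$. The converse inclusion is clear.
\end{proof}

\subsection{Open log Calabi--Yau surfaces}

\begin{proposition}\label{prop:all-bir}
Let $X=U_\univ$, or let $X=U_\xi$ with $D_\xi$ not semi-definite. Then every autoequivalence of $\perf X$ is birational.
\end{proposition}

\begin{proof}
As $X$ is not proper, objects with proper support have rank zero. So for every proper curve $C\subset X$,
\begin{equation}\label{eq:radical}
[E_p]\cdot C=-\chi(\cO_p,\Phi\cO_C)=0.
\end{equation}
By Corollary \ref{cor:brick}(2), $\Delta=\pm[E_p]$ is effective. By Lemma \ref{lem:correct}(1), it suffices to show that $\Delta=0$.

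Let $X=U_\univ$, and choose $\eta$ with $\Delta\subset U_\eta$. The group $\Pic Y_\eta$ is generated by the components of $D_\eta$ and the images of the curves $C_v$, $v\in S_\eta$. The divisor $\Delta$ has degree zero on all of them, so $\Delta=0$.

Let $X=Y\setminus D$. If $D$ supports a divisor of positive square, then $\Delta^2=0$ and the Hodge index theorem give $\Delta=0$.

Otherwise $D$ is negative definite. Choose an ample $H$ and integers $a_i>0$ such that $H'=H+\sum a_iD_i$ has degree zero on each component $D_i$. Then $H'$ is nef and big. For the distinguished complex structure, such a line bundle is trivial on $D$ \cite[Section 2.2]{HK1}. By Kawamata--Viehweg vanishing, $H^1(Y,\cO(H'-D))=0$. So some member of $|H'|$ is disjoint from $D$. Now \eqref{eq:radical} gives $0=\Delta\cdot H'=\Delta\cdot H$, and $\Delta=0$.
\end{proof}

Let $Z_1,Z_2,\ldots\subset U_\univ$ be pairwise disjoint finite unions of curves $C_v$, and let $\beta_i\in\Br(Z_i)$. The kernel of $\beta_i$ is identified with the structure sheaf of the diagonal outside $Z_i\times Z_i$. So these kernels glue to a perfect kernel with support proper over both factors. We call the resulting functor $\prod_i\beta_i$ a \emph{locally finite product}.

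After composing with $r_\xi$, it agrees with the product of the finitely many $\beta_i$ for which $Z_i$ meets $U_\xi$. By Lemma \ref{lem:local}(2), it has inverse $\prod_i\beta_i^{-1}$. Let $\hBr$ be the group generated by $\Br(U_\univ)$ and all locally finite products.

\begin{theorem}\label{thm:univ-B}
We have $\Auteq\perf U_\univ=\Z\times(\hBr\rtimes\Bir_e(\bP^2,\pm\Omega))$.
\end{theorem}

\begin{proof}
By \cite[Theorem 1.1]{KW}, $\Aut U_\univ=\Bir_e(\bP^2,\pm\Omega)$. By Proposition \ref{prop:all-bir}, it remains to show that $\ker\rho=\hBr$. Clearly $\hBr\subset\ker\rho$.

Let $\Phi\in\ker\rho$. The support of the kernel $\cK$ in Lemma \ref{lem:kernel} is closed, so it contains the diagonal. Hence $p\in\Supp E_p$ for all $p$. By Lemma \ref{lem:correct}(2), the complement of $\Reg\Phi$ is the union of the connected curves $\Supp E_p$, $p\notin\Reg\Phi$. We modify $\Phi$ in three steps.

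First, by Proposition \ref{prop:finite}, we may compose with an element of $\Br(U_\univ)$ so that $(\C^*)^2\subset\Reg\Phi$. Each component of the complement of $\Reg\Phi$ is now a finite or infinite chain of curves $C_v$.

Second, consider an infinite component. As $p$ goes to infinity along it, so does $\Supp E_p$, by \eqref{eq:meets} and the properness of $\Supp\Phi G_v$. So in each infinite component we can choose a sequence of points $p_i$ going to infinity, with the $\Supp E_{p_i}$ pairwise disjoint. Apply Lemma \ref{lem:correct}(2) at all of these points simultaneously, using one locally finite product. Afterwards, every component $Z_i$ of the complement of $\Reg\Phi$ is a finite chain.

Third, noetherian induction gives an element of $\Br(Z_i)$ which corrects all points of $Z_i$. After composing with the locally finite product of these elements, we have $\Reg\Phi=U_\univ$.

By Lemmas \ref{lem:kernel}(3) and \ref{lem:local}(2), $\Phi$ is now the tensor product with the line bundle $\Phi\cO$. This bundle is trivial on $(\C^*)^2$, so it has the form $\cO(\sum n_vC_v)$. By \eqref{eq:linebundle}, tensoring with it is the composite of two locally finite products: one over the $C_{j\nn}$ with $j$ even, and one over those with $j$ odd.
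\end{proof}

\section{Mirror symplectomorphisms}

\subsection{Mirror symmetry: review}
The Weinstein domain $M_\xi$ has an almost-toric fibration $\pi_\xi$, with one nodal fibre over each point of $S_\xi$. For $\eta\ge\xi$, the subdomain $M_\xi\subset M_\eta$ is a union of fibres of $\pi_\eta$. Both $H_1(M_\xi;\Z)$ and $H_1(U_\xi;\Z)$ are the quotient of $\Z^2$ by the span of $S_\xi$. We use the following results.

\begin{enumerate}[(A)]
\item \cite{HK1}, \cite[Theorem 1.2 and Corollary 1.3]{KW}. There are equivalences $\cW(M_\xi)\simeq\perf U_\xi$ which match Viterbo restriction with restriction of sheaves, and $\cW(M_\univ)$ is defined as the limit. The map $\phi^\vee$ induces $\phi_*$. If $H_1(U_\xi;\Z)=0$, every automorphism of $U_\xi$ is induced by a graded symplectomorphism of $M_\xi$.
\item \cite[Propositions 5.1 and 5.2]{HK2}. For each $(-2)$-curve $C\subset U_\xi$ and each $n\in\Z$, the sheaf $\cO_C(n)$ is mirror to a Lagrangian sphere in $M_\xi$. For $C=C_{j\nn}$, this sphere lies over the segment from $j\nn$ to $(j+1)\nn$.
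\item \cite[Theorem 1.1]{HK2}. If $L\in\Pic Y_\xi$ is trivial on $D_\xi$, then $L\otimes(-)$ is induced by a Lagrangian translation of $M_\xi$. This map acts by translations on the smooth fibres of $\pi_\xi$.
\item \cite[Lemma 4.20]{HK2}. Taking classes of Lagrangians identifies $K(U_\xi)$ with $H_2(M_\xi,\partial M_\xi)$. The rank corresponds to the intersection number with a smooth fibre of $\pi_\xi$.
\item \cite{HK1,HK2}. If $D_\xi$ is semi-definite, then $U_\xi$ has a proper elliptic fibration over $\mathbb{A}^1$, and $M_\xi$ is the complement of a neighbourhood of a smooth anticanonical curve in a del Pezzo surface.
\end{enumerate}

Graded symplectomorphisms of the domain $M_\xi$ act on $\cW(M_\xi)$ \cite[Section 2]{KS}. A Dehn twist acts on objects as the corresponding spherical twist; this is \cite[Corollary 17.17]{Se}, in the wrapped form used in \cite{HK2}. By Lemma \ref{lem:kernel}(3), an autoequivalence is determined by its action on objects, so the two functors agree.

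We say that a graded exact symplectomorphism $\psi$ of $M_\univ$ \emph{induces} $\Phi$ if, for each $\xi$, Viterbo restriction along the embedding $\psi^{-1}|_{M_\xi}$ is homotopic to $r_\xi\Phi$. (See \cite{Sy} for restriction along such embeddings.) This notion is compatible with composition, and $\Phi$ is unique by Lemma \ref{lem:local}(2). Each $\psi$ below agrees on any compact set with a finite word in Dehn twists and maps $\phi^\vee$. So the restriction in question is the action of such a word followed by $r_\xi$.

\subsection{The universal mirror}

\begin{theorem}\label{thm:univ-A}
Every element of $\Br(U_\univ)$ is induced by a finite product of Dehn twists, and every locally finite product is induced by a locally finite product of Dehn twists. Hence every autoequivalence of $\cW(M_\univ)$ is induced by a graded exact symplectomorphism.
\end{theorem}

\begin{proof}
Let $C\subset U_\xi$ be a $(-2)$-curve, and take the sphere in $M_\xi$ mirror to $\cO_C(n)$. For $\eta\ge\xi$, view it as an object of $\cW(M_\eta)$. Its mirror is indecomposable, so has connected support, and it restricts to $\cO_C(n)$ on $U_\xi$. As $C$ is proper, $C$ is both open and closed in this support. So the mirror is $\cO_C(n)$ for every $\eta$, and the Dehn twist induces $T_{\cO_C(n)}$.

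Now consider $\prod_i\beta_i$, with $\beta_i\in\Br(Z_i)$. By (B), $\beta_i$ is induced by a product $\psi_i$ of Dehn twists supported over an arbitrarily small neighbourhood of the union of the segments attached to $Z_i$. Disjoint curves $C_v$ have disjoint segments, and each compact set meets finitely many segments. So the $\psi_i$ can be chosen with disjoint, locally finite supports.

Their product $\psi$ is then a graded symplectomorphism. It is exact, since $H^1(M_\univ;\R)=0$. On each $M_\xi$, the map $\psi^{-1}$ agrees with the inverse of any sufficiently large finite subproduct. So $\psi$ induces $\prod_i\beta_i$.

The shift is induced by a change of grading. The last claim now follows from (A) and Theorem \ref{thm:univ-B}.
\end{proof}

Together with Theorem \ref{thm:univ-B}, this proves Theorem \ref{thm:main}.

\subsection{Mirrors of finite type}

\begin{theorem}\label{thm:finite-A}
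If $H_1(U_\xi;\Z)=0$, then every autoequivalence of $\cW(M_\xi)$ is induced by a graded symplectomorphism of $M_\xi$.
\end{theorem}

\begin{proof}
Write $U=U_\xi$ and $M=M_\xi$.

\emph{Birational autoequivalences.} By Proposition \ref{prop:finite}, (A) and (B), it suffices to realise $\Pic U$. This group is generated by the restrictions of the $\cO(C_v)$, $v\in S_\xi$. Choose $\eta\ge\xi$ such that all these curves lie in $U_\eta$.

By (C), tensoring with $\cO(C_v)$ is induced by a Lagrangian translation of $M_\eta$. This map preserves the subdomain $M$. Its restriction to $M$ is exact, because $H^1(M;\R)=0$. Viterbo restriction intertwines the two actions and is essentially surjective. So the restricted map induces the tensor product with $\cO(C_v)|_U$.

If $D_\xi$ is not semi-definite, Proposition \ref{prop:all-bir} finishes the proof.

\emph{The semi-definite case.} By (E), $M$ is the complement of a neighbourhood of an anticanonical curve $\Gamma$ in a del Pezzo surface. As $H_1(M;\Z)=0$, this surface is a blow-up of $\bP^2$. By the Gysin sequence and the Hodge index theorem, the radical $R\subset H_2(M;\Z)$ of the intersection form is $H_1(\Gamma;\Z)$.

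The space of smooth plane cubics with the requisite number of general marked points maps to the space of smooth cubics with connected fibres. So its monodromy on $H_1(\Gamma;\Z)$ is all of $\mathrm{SL}_2(\Z)$. Parallel transport therefore gives graded symplectomorphisms of $M$ which act transitively on the primitive vectors of $R$.

Use (D) to identify $\Hom(K(U),\Z)$ with $H_2(M;\Z)$. The rank function $\rk$ is a primitive vector of $R$, since a fibre of $\pi_\xi$ can be moved into $\partial M$.

For any autoequivalence $\Phi$, the function $\rk\circ\,\Phi=\chi(-,E_p)$ is primitive. By \eqref{eq:radical} and Zariski's lemma, $[E_p]$ is a rational combination of fibres of the elliptic fibration. So $\rk\circ\,\Phi$ lies in the rational plane spanned by the rank and the fibre degree. Applying this to the monodromy maps shows that this plane is $R\otimes\Q$.

Thus, for arbitrary $\Phi$, the function $\rk\circ\,\Phi$ is a primitive vector of $R$. After composing $\Phi$ with a monodromy map, we may assume that $\rk\circ\,\Phi=\pm\rk$. Then $[E_p]$ has degree zero against an ample bundle. By Corollary \ref{cor:brick}(2), $[E_p]=0$. So $\Phi$ is birational by Lemma \ref{lem:correct}(1), and the first part of the proof applies.
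\end{proof}

\subsection{Application: the open cubic surface}
Let $U_C$ be the open cubic surface of \cite{KW}, obtained by blowing up $\bP^2$ twice at the distinguished point of each toric divisor. Let $M_C$ be its mirror. Keating and Ward embed $\Aut U_C$, which contains $\Z/2*\Z/2*\Z/2$, in the graded symplectic mapping class group of $M_C$.

The first exceptional curves over the three points, together with the strict transform of the line $1+x+y=0$, form a $D_4$ configuration in $U_C$. So the results of \cite{IU,Ue1,Ue2} on chains and cycles do not apply. The boundary has self-intersection $3$, and $H_1(U_C;\Z)=0$. Theorem \ref{thm:intro-finite} therefore gives
\[
\Auteq\cW(M_C)\cong\Z\times\big(\langle\Br(U_C),\Pic U_C\rangle\rtimes\Aut U_C\big),
\]
and every element of this group is induced by a graded symplectomorphism of $M_C$.

\end{document}
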